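\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
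\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar{\partial}}
\newcommand{\tu}{\tilde u}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lin}{\operatorname{lin}}
\newcommand{\Quad}{\operatorname{quad}}

\begin{document}

\title[Random data for the Einstein vacuum equations]{Random data Cauchy theory for the Einstein vacuum equations below bounded $L^2$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein vacuum equations for initial data on $\bR^3$ whose transverse-traceless part is the unit-scale randomization of a small element of $H^s \times H^{s-1}$. For $s > \frac{16}{9}$ we prove that, with high probability, the constraint equations can be solved and the data have a vacuum development on a unit time interval. No symmetry or directional regularity is assumed, and the curvature of the data is in general not square integrable. The proof uses a high-low decomposition at every dyadic scale and a substitute for the unit-scale Bernstein inequality along the null foliations of a rough metric.
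\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the Einstein vacuum equations
\begin{equation} \label{equ:einstein}
 \Ric(g) = 0 \text{ on } [0,1] \times \bR^3.
\end{equation}
The initial data are a Riemannian metric $\bar g$ and a symmetric $2$-tensor $K$ on $\bR^3$, which must satisfy the constraint equations
\begin{equation} \label{equ:constraints}
 R(\bar g) = |K|_{\bar g}^2 - (\tr_{\bar g} K)^2, \qquad \dv_{\bar g} K = d (\tr_{\bar g} K).
\end{equation}
We construct random solutions of \eqref{equ:constraints} of regularity $H^s \times H^{s-1}$ with $\frac{16}{9} < s < 2$ and show that they have vacuum developments with high probability. These regularities lie below the level $s = 2$ of square integrable curvature, where the deterministic theory for general data ends.

\medskip

Local existence for \eqref{equ:einstein} goes back to Choquet-Bruhat \cite{CB}, who used wave coordinates to obtain a system of quasilinear wave equations. Energy estimates solve this system for $s > \frac52$ \cite{HKM}. With Strichartz estimates for rough metrics, Bahouri and Chemin \cite{BC} reached $s > \frac94$ and Tataru \cite{Tataru} reached $s > \frac{13}{6}$. The range $s > 2$ is due to Klainerman and Rodnianski \cite{KR2} and to Smith and Tataru \cite{ST}. Finally, the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS} controls the time of existence for maximal data by the volume radius and the $L^2$ norms of $\Ric(\bar g)$ and $\bar\nabla K$. Although the scaling exponent is $\frac32$, there are serious obstructions to going further. The $L^2$ norm of the curvature is critical for the control of null hypersurfaces \cite{KRS}, and in wave coordinates local existence already fails in $H^2$ (see Lindblad \cite{Lindblad} and Ettinger-Lindblad \cite{EL}).

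\medskip

The known results without an $L^2$ bound on the curvature use additional structure. Luk and Rodnianski \cite{LR1, LR2} construct spacetimes that are rough in null directions but regular along a family of two-dimensional surfaces. Huneau and Luk \cite{HL} and Touati \cite{Touati} construct families of smooth solutions that oscillate rapidly along finitely many phases. For quasilinear wave equations, Wang \cite{Wang} reaches $s > \frac32$ in spherical symmetry. It is natural to ask whether typical data, which are rough in all directions, can be evolved below $H^2$.

\medskip

For semilinear equations, questions of this kind have been studied extensively since the work of Bourgain \cite{B96} and of Burq and Tzvetkov \cite{BT}. On Euclidean space, L\"uhrmann and Mendelson \cite{LM} randomized the data by a unit-scale decomposition in frequency (see also \cite{ZF}, \cite{BOP}). They observed that Bernstein's inequality costs no derivatives on each piece, and they combined the resulting averaging effects with the high-low method \cite{B98}, \cite{CO}. Random data results for geometric equations include \cite{KLS} and \cite{BLS}. The work closest to ours is that of Bringmann \cite{Bringmann}, who solved the semilinear equation $\Box u = |\nabla u|^2$ on $\bR^3$ for randomized data with $s \geq 1.984$. We are not aware of an earlier result for \eqref{equ:einstein}--\eqref{equ:constraints} with rough random data.

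\medskip

The pair $(\bar g, K)$ cannot be randomized directly, because this would destroy \eqref{equ:constraints}. We randomize the free data in the parametrization of Arnowitt, Deser and Misner \cite{ADM}. A symmetric $2$-tensor on $\bR^3$ is transverse-traceless (TT) if its trace and divergence with respect to the Euclidean metric $\mathbf e$ vanish. Fix a real-valued $\varphi \in C_c^\infty(\{|\xi| \leq 2\})$ with $\sum_{k \in \bZ^3} \varphi(\xi - k) = 1$, and let $P_k$ be the Fourier multiplier with symbol $\varphi(\xi - k)$. Let $h_{k,i}$, for $k \in \bZ^3$ and $i \in \{1,2\}$, be independent real random variables on $(\Omega, \bP)$ such that
\begin{equation} \label{equ:subgaussian}
 \mathbb{E}\, e^{t h_{k,i}} \leq e^{c_0 t^2} \text{ for all } t \in \bR.
\end{equation}
For a pair of real TT tensors $f = (f_1, f_2) \in \cH^s := H^s(\bR^3) \times H^{s-1}(\bR^3)$ we set
\begin{equation} \label{equ:randomization}
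 f_i^\omega = \re \sum_{k \in \bZ^3} h_{k,i}(\omega) P_k f_i, \qquad i = 1,2.
\end{equation}
These tensors are again TT. We look for a function $\phi$ and a vector field $Y$ such that
\begin{equation} \label{equ:adm}
 \bar g = (1 + \phi) \mathbf e + f_1^\omega, \qquad K = f_2^\omega + \cD Y, \qquad (\cD Y)_{ij} = \pa_i Y_j + \pa_j Y_i - \tfrac12 \mathbf e_{ij} \dv Y,
\end{equation}
solve \eqref{equ:constraints}. The development is constructed in wave coordinates, $g^{\alpha\beta} \Gamma^\mu_{\alpha\beta} = 0$, with the usual values at $t = 0$,
\begin{equation} \label{equ:wave_data}
 \begin{gathered}
 g_{00} = -1, \qquad g_{0l} = 0, \qquad g_{ij} = \bar g_{ij}, \\
 \pa_t g_{00} = 2 \tr_{\bar g} K, \qquad \pa_t g_{0l} = \bar g^{ij} \bigl( \pa_i \bar g_{jl} - \tfrac12 \pa_l \bar g_{ij} \bigr), \qquad \pa_t g_{ij} = -2 K_{ij}.
 \end{gathered}
\end{equation}
We write $\mathbf m$ for the Minkowski metric. Our main result is the following.

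\begin{theorem} \label{thm:main}
 Let $\frac{16}{9} < s < 2$. There are constants $\eps, c, C > 0$, depending only on $s$, $c_0$ and $\varphi$, with the following property. For every pair of real TT tensors $f \in \cH^s$ there is an event $\Omega_f$ with
 \begin{equation} \label{equ:probability}
  \bP(\Omega_f) \geq 1 - C e^{-c/\|f\|_{\cH^s}^2}
 \end{equation}
 on which the following statements hold.
 \begin{itemize}
  \item[(i)] There exist $\phi, Y \in \dot H^1(\bR^3)$ with gradients in $H^{s-1}(\bR^3)$ such that \eqref{equ:adm} solves \eqref{equ:constraints} in the sense of distributions.
  \item[(ii)] There exists a continuous Lorentzian metric $g$ on $[0,1] \times \bR^3$ with
  \begin{equation*}
   g - \mathbf m \in C\bigl([0,1]; \dot H^1\bigr), \qquad \pa g \in C\bigl([0,1]; H^{s-1}\bigr) \cap L^2\bigl([0,1]; C^\eps\bigr),
  \end{equation*}
  which attains the data \eqref{equ:wave_data}, satisfies the wave coordinate condition and solves \eqref{equ:einstein} in the sense of distributions.
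  \item[(iii)] The classical vacuum metrics obtained by restricting \eqref{equ:randomization} to $|k| \leq N$, with $N$ dyadic, all exist on $[0,1] \times \bR^3$ and converge to $g$ in the spaces in (ii).
 \end{itemize}
 The solution is unique in the sense described in Remark \ref{rem:uniqueness}.
\end{theorem}

To prove Theorem \ref{thm:main} we add the dyadic blocks of the data one at a time. The block at frequency $N$ is propagated linearly on the spacetime generated by the lower blocks, of which it is independent. This form of the high-low method is due to Bringmann \cite{Bringmann}. The main difficulty is that the unit-scale Bernstein inequality of \cite{LM} does not survive the evolution. A variable metric bends the rays, so a wave that starts in a unit cube in frequency spreads over a region of diameter comparable to $N$.

\medskip

We show that such a wave nevertheless stays bounded, up to an error of relative size $N^{-(s-1)/2}$ in $L^2$ (Proposition \ref{prop:parametrix}). The reason is that null hypersurfaces issuing from planes do not focus. Here we use the cancellation in the Raychaudhuri equation exploited by Klainerman and Rodnianski \cite{KR1}, and we follow Smith and Tataru \cite{ST} in writing the hypersurfaces as graphs and working at the parabolic scale. The constraint equations preserve the plane wave form of each piece (Section \ref{sec:constraints}). The remainder then has regularity $s + \frac{s-1}{2}$, which exceeds Tataru's exponent $\frac{13}{6}$ exactly when $s > \frac{16}{9}$.

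\begin{remark} \label{rem:uniqueness}
 We prove that $\pa g \in L^2([0,1]; \cZ)$ for the space $\cZ \subset C^\eps$ defined in \eqref{equ:spaces}. The metric $g$ is the only solution of the reduced equations \eqref{equ:reduced} with data \eqref{equ:wave_data} that has this property and the regularity in (ii). The pair $(\phi, Y)$ is the unique small solution given by Lemma \ref{lem:constraints}. We do not prove uniqueness among developments in other gauges.
\end{remark}

\begin{remark}
 The bound \eqref{equ:probability} has content only when $\|f\|_{\cH^s}$ is small. For arbitrary $f$, the Borel-Cantelli lemma shows that almost surely the conclusions hold for $2^{-j} f$ for all large $j$. We do not claim that $\frac{16}{9}$ is optimal.
\end{remark}

Our second result shows that the roughness of these data is not an effect of the coordinates.

\begin{theorem} \label{thm:curvature}
 In the setting of Theorem \ref{thm:main}, let the $h_{k,i}$ be standard Gaussians. If $f_1 \notin H^2$, then $\Ric(\bar g) \notin L^2(\bR^3)$ for almost every $\omega \in \Omega_f$. If $f_2 \notin H^1$, then $\bar\nabla K \notin L^2(\bR^3)$ for almost every $\omega \in \Omega_f$.
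\end{theorem}

\noindent {\it Notation:} We write $\nabla$ for the spatial gradient, $\pa = (\pa_t, \nabla)$ and $w[t] = (w(t), \pa_t w(t))$. The space $\dot H^1$ consists of the $L^6$ functions with gradient in $L^2$, and $C^\eps$ is the inhomogeneous H\"older space. The letters $N, \lambda, \lambda', \Lambda$ denote dyadic integers, and $\Pi_\lambda$ are the Littlewood-Paley projections, with $\Pi_1$ containing all low frequencies. We put $\sigma = s - 1 \in (\frac79, 1)$, fix $\eps > 0$ with
\begin{equation} \label{equ:eps}
 \tfrac32 \sigma > \tfrac76 + 20 \eps,
\end{equation}
and set
\begin{equation*}
 \eta = \sigma - 5\eps > \tfrac23, \qquad \kappa = \tfrac76 + \eps, \qquad p = \tfrac{2}{1 - 3\eps}, \qquad q = \tfrac{3}{\eps}, \qquad r_0 = \lceil \tfrac{6}{\eps} \rceil,
\end{equation*}
\begin{equation} \label{equ:spaces}
 \cX = H^\sigma \cap C^\eta, \qquad \cZ = C^\eps \cap \bigl( C^\eta + H^{\kappa + \eps} \bigr).
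\end{equation}
Note that $H^2 \subset \cZ$. Throughout, $\delta > 0$ is a sufficiently small constant. Implicit constants may depend on $s$, $\eps$, $c_0$ and $\varphi$, but not on $\delta$.

\medskip

\noindent {\it Organization of the paper:} Section \ref{sec:prelim} collects estimates for wave equations and for random series. We solve the constraint equations in Section \ref{sec:constraints} and establish the averaging effects in Section \ref{sec:averaging}. Theorems \ref{thm:main} and \ref{thm:curvature} are proved in Sections \ref{sec:main} and \ref{sec:curvature}.

\section{Deterministic and probabilistic preliminaries} \label{sec:prelim}

\subsection{Deterministic preliminaries}

Let $u = g - \mathbf m$. In wave coordinates, after division by $-g^{00}$, the equations \eqref{equ:einstein} become the reduced equations
\begin{equation} \label{equ:reduced}
 G^{\alpha\beta}(u) \pa_\alpha \pa_\beta u = Q(u)(\pa u, \pa u), \qquad G^{00} = -1.
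\end{equation}
Here $G$ and the symmetric bilinear map $Q$ are smooth near $u = 0$, and $G(0) = \mathbf m^{-1}$.

\begin{definition}
 A solution $u$ of \eqref{equ:reduced} on an interval $I \subset [0,1]$ is called small if $u \in C(I; \dot H^1)$, $\pa u \in C(I; H^\sigma)$ and
 \begin{equation*}
  \|\pa u\|_{L^\infty_t H^\sigma} + \|\pa u\|_{L^2_t \cZ} \leq \delta.
 \end{equation*}
 A small solution on $[0,1]$ is called $N$-admissible if moreover $\pa u \in C([0,1]; H^{r_0})$ and
 \begin{equation*}
  \|\pa u(0)\|_{C^\eps} \leq \delta, \qquad \|\pa u\|_{L^\infty_t H^r} \leq N^{r - \sigma} \text{ for } 1 \leq r \leq r_0.
 \end{equation*}
\end{definition}

By Sobolev embedding, a small solution satisfies $\|u(t)\|_{C^\eps} + \|\nabla u(t)\|_{L^3} \lesssim \delta$. Smooth functions of $u(t)$ are therefore bounded multipliers on $H^1$, and hence on $H^r$ for $|r| \leq 1$.

\begin{proposition}[Classical theory, \cite{CB}, \cite{HKM}, \cite{BCD}] \label{prop:classical}
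 Let $u(0) \in \dot H^1$ and $\pa u(0) \in H^{r_0}$ with $\|\pa u(0)\|_{H^\sigma} \leq \delta$. Then \eqref{equ:reduced} has a unique local solution with $\pa u \in C_t H^{r_0}$. As long as $t \leq 1$ and $\|\pa u\|_{L^2([0,t]; L^\infty)} \leq \delta$, the solution can be continued and satisfies
 \begin{equation} \label{equ:energy}
  \|\pa u(t)\|_{H^r} \lesssim \|\pa u(0)\|_{H^r}, \qquad 0 \leq r \leq r_0.
 \end{equation}
 If the data are given by \eqref{equ:wave_data} and \eqref{equ:constraints} holds, then $g = \mathbf m + u$ satisfies the wave coordinate condition and $\Ric(g) = 0$.
\end{proposition}

\begin{proposition}[Strichartz estimates with loss, \cite{Tataru}] \label{prop:tataru}
 Let $G^{\alpha\beta}$ be uniformly close to $\mathbf m^{-1}$ on $[0,1] \times \bR^3$ with $\|\pa G\|_{L^1_t L^\infty_x} \lesssim 1$. Let $p > 2$ and $\frac1p + \frac{1}{\tilde p} = \frac12$. Then for $\lambda \geq 2$,
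 \begin{equation*}
  \lambda^{1 - \frac2p - \frac{1}{3p}} \|\Pi_\lambda w\|_{L^p_t L^{\tilde p}_x} \lesssim \|\pa w\|_{L^\infty_t L^2_x} + \|G^{\alpha\beta} \pa_\alpha \pa_\beta w\|_{L^1_t L^2_x}.
 \end{equation*}
\end{proposition}

We need this estimate at two levels of regularity. For a small solution $u$, let $\cP = \pa_\alpha G^{\alpha\beta}(u) \pa_\beta$. For functions $w$ with values in $\dot H^1$ define
\begin{align*}
 \|w\|_{S^1} &= \|\pa w\|_{L^\infty_t L^2_x} + \sup_\lambda \lambda^{-\kappa} \|\Pi_\lambda \pa w\|_{L^p_t L^\infty_x}, \\
 \|w\|_{S^{1/3}} &= \|\pa w\|_{L^\infty_t H^{-2/3}} + \sup_\lambda \lambda^{\frac13 - \kappa} \|\Pi_\lambda w\|_{L^p_t L^\infty_x}.
\end{align*}
We will often use that
\begin{equation} \label{equ:low_high}
 \|\Pi_1 w\|_{W^{1,\infty}} + \|\Pi_{>1} w\|_{H^{1/3}} \lesssim \|\nabla w\|_{H^{-2/3}}.
\end{equation}

\begin{lemma} \label{lem:linear}
 Let $u$ be a small solution on $[0,T]$. Then
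 \begin{equation} \label{equ:S1}
  \|w\|_{S^1} \lesssim \|\pa w(0)\|_{L^2} + \|\cP w\|_{L^1_t L^2_x}.
 \end{equation}
 Moreover, if $\cP w = H + \sum_\lambda \Pi_\lambda H_\lambda$, then
 \begin{equation} \label{equ:S13}
  \|w\|_{S^{1/3}} \lesssim \|\pa w(0)\|_{H^{-2/3}} + \|H\|_{L^1_t H^{-2/3}} + \sum_\lambda \lambda^{\kappa - \frac23} \|H_\lambda\|_{L^{p'}_t L^1_x}.
 \end{equation}
\end{lemma}
\begin{proof}
 Extend $G$ to be constant in time outside $[0,T]$. With $\pi = \pa_t w - G^{0j} \pa_j w$, the equation $\cP w = 0$ is the system
 \begin{equation} \label{equ:system}
  \pa_t w = \pi + G^{0j} \pa_j w, \qquad \pa_t \pi = \pa_j \bigl( G^{0j} \pi + (G^{ij} + G^{0i} G^{0j}) \pa_i w \bigr).
 \end{equation}
 Its propagator $S(t,t')$ is bounded on $\dot H^1 \times L^2$ and on $\cH^1$ by the energy inequality. It preserves the form $\int (w \pi' - \pi w') \, dx$, so by duality it is bounded on $\cH^0$, and by interpolation on $\cH^\theta$ for $0 \leq \theta \leq 1$. We claim that solutions of \eqref{equ:system} satisfy
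 \begin{equation} \label{equ:homogeneous}
  \|\Pi_\lambda w\|_{L^p_t L^\infty_x} \lesssim \lambda^{\kappa - \theta} \|(w, \pi)(0)\|_{\cH^\theta}, \qquad 0 \leq \theta \leq 1.
 \end{equation}
 For $\theta = 1$, even with the norm of $\dot H^1 \times L^2$ on the right, this follows from Proposition \ref{prop:tataru} and Bernstein's inequality, since $\frac{7}{3p} + \frac{3}{\tilde p} = \kappa$. For $\theta = 0$ we use that
 \begin{equation*}
  \|[\Pi_\lambda, b]\|_{H^{-1} \to H^1} \lesssim \lambda \|\nabla b\|_{L^\infty},
 \end{equation*}
 which is Schur's test for the kernel of the commutator, differentiated at most once in each variable. Thus, for data of norm one in $\cH^0$, the pair $\Pi_\lambda(w, \pi)$ solves \eqref{equ:system} with data of size $O(\lambda)$ in $\cH^1$ and a source of size $O(\lambda)$ in $L^1_t \cH^1$. Duhamel's formula gives \eqref{equ:homogeneous} for $\theta = 0$, and interpolation gives the remaining cases.

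 For a solution of finite energy, $\pa_\alpha (w, \pi)$ solves \eqref{equ:system} with data in $\cH^0$ and a source in $L^1_t \cH^0$, both of size $O(\|\pa w(0)\|_{L^2})$. The case $\theta = 0$ and Duhamel's formula now yield \eqref{equ:S1}.

 In \eqref{equ:S13}, the evolution of $(\Pi_1 w(0), 0)$ is controlled by \eqref{equ:S1}. The rest of the data and the source $H$ are controlled by \eqref{equ:homogeneous} with $\theta = \frac13$. The dual of \eqref{equ:homogeneous} with $\theta = \frac23$ is
 \begin{equation*}
  \Bigl\| \int S(0,t) (0, \Pi_\lambda H_\lambda(t)) \, dt \Bigr\|_{\cH^{1/3}} \lesssim \lambda^{\kappa - \frac23} \|H_\lambda\|_{L^{p'}_t L^1_x}.
 \end{equation*}
 Since $p' < p$, the Christ-Kiselev lemma \cite{CK} completes the proof.
\end{proof}

As in \cite{AIT}, differences of solutions are estimated in a fractional space below the energy level. This is the reason for the definition of $\cZ$.

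\begin{lemma} \label{lem:difference}
 If $u$ and $\tu$ are small solutions on $[0,T]$, then $\|\tu - u\|_{S^{1/3}} \lesssim \|\pa(\tu - u)(0)\|_{H^{-2/3}}$.
\end{lemma}
\begin{proof}
 Let $w = \tu - u$, whose $S^{1/3}$ norm is finite by Sobolev embedding, and let $\rho(t) = \|\pa u(t)\|_\cZ + \|\pa \tu(t)\|_\cZ$. Denote by $B$ any product of a smooth function $b(u, \tu)$ with a component of $\pa u$ or $\pa \tu$. Because $G^{00}$ is constant, $\cP w$ is a sum of terms of the form $B \pa w$, $(\nabla B) w$ and $B B w$. By \eqref{equ:S13}, it suffices to show that each contributes $O(\delta \|w\|_{S^{1/3}})$.

 We have $\|B\|_{L^\infty} \lesssim \rho$ and $\|B\|_{H^\sigma} \lesssim \delta$. Splitting $b$ at frequency $\lambda/16$ and using $\|\Pi_{> \lambda/16} b\|_{L^\infty} \lesssim \lambda^{-1} \rho$ for $\lambda \geq 16$, we can write $\Pi_\lambda B = B'_\lambda + B''_\lambda$, where both terms have frequency $\sim \lambda$ and
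 \begin{equation*}
  \|B'_\lambda\|_{L^\infty} \lesssim (\rho + \rho^2) \lambda^{-\eta}, \qquad \|B''_\lambda\|_{L^2} \lesssim \rho \lambda^{-\kappa - \eps}.
 \end{equation*}
 By \eqref{equ:low_high}, the terms $B B w$ and $(\nabla B) \Pi_1 w$ are acceptable in $L^1_t H^{-2/3}$. Let $w^h = \Pi_{>1} w$ and decompose $B \pa w$ and $(\nabla B) w^h$ into paraproducts. The parts in which $B$ has the lower frequency are bounded in $H^{-2/3}$ by $C \|B\|_{L^\infty} \|\pa w\|_{H^{-2/3}}$. The same holds for the part of $B \pa w$ in which $B$ has the higher frequency, since the Sobolev index is negative. For the corresponding part of $(\nabla B) w^h$ we have
 \begin{align*}
  \|\nabla \Pi_\lambda B \, \Pi_{\leq \lambda/16} w^h\|_{L^1_t H^{-2/3}} &\lesssim \delta \lambda^{\frac13} \bigl( \lambda^{-\eta} \|w^h\|_{L^\infty_t L^2_x} + \lambda^{-\kappa - \eps} \|\Pi_{\leq \lambda/16} w^h\|_{L^p_t L^\infty_x} \bigr) \\
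  &\lesssim \delta \lambda^{-\eps} \|w\|_{S^{1/3}}.
 \end{align*}
 It remains to treat the terms in which both factors have frequency $\sim \lambda$. Those containing $B'_\lambda$ are $O(\delta \lambda^{\frac23 - \eta} \|w\|_{S^{1/3}})$ in $L^1_t L^2_x$, which is summable because $\eta > \frac23$. Those containing $B''_\lambda$ are $O(\delta \lambda^{\frac23 - \kappa - \eps} \|w\|_{S^{1/3}})$ in $L^{p'}_t L^1_x$ and have frequencies $\lambda' \lesssim \lambda$. Their contribution to the last sum in \eqref{equ:S13} is $O(\delta \lambda^{-\eps} \|w\|_{S^{1/3}})$, which is also summable.
\end{proof}

\subsection{Probabilistic preliminaries}

By \cite[Lemma 3.1]{BT}, assumption \eqref{equ:subgaussian} implies
\begin{equation} \label{equ:khinchin}
 \Bigl\| \sum_{k,i} h_{k,i} c_{k,i} \Bigr\|_{L^j(\Omega)} \lesssim \sqrt{j} \Bigl( \sum_{k,i} |c_{k,i}|^2 \Bigr)^{1/2}, \qquad j \geq 2.
\end{equation}
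If a random variable $\Theta \geq 0$ satisfies $\|\Theta\|_{L^j(\Omega)} \lesssim \sqrt{j} \|f\|_{\cH^s}$ for all $j \geq q$, then Chebyshev's inequality with the optimal $j$ gives
\begin{equation} \label{equ:tail}
 \bP(\Theta > t) \leq C e^{-c t^2/\|f\|_{\cH^s}^2} \text{ for all } t > 0.
\end{equation}

Let $\Phi_{k,1} = (\nabla P_k f_1, 0)$ and $\Phi_{k,2} = (0, P_k f_2)$. We write $k \sim N$ for $\frac{N}{2} < |k| \leq N$ if $N \geq 2$, and for $|k| \leq 1$ if $N = 1$. Define
\begin{equation*}
 \Phi_N = \re \sum_{k \sim N, \, i} h_{k,i} \Phi_{k,i}, \qquad \Phi_{\leq N} = \sum_{N' \leq N} \Phi_{N'},
\end{equation*}
and note that
\begin{equation} \label{equ:square_sum}
 \sum_N N^{2\sigma} \sum_{k \sim N, \, i} \|\Phi_{k,i}\|_{L^2}^2 \lesssim \|f\|_{\cH^s}^2.
\end{equation}

\begin{lemma} \label{lem:random_data}
 The random variable $\Theta_1 = \bigl( \sum_N \|\Phi_N\|_{H^\sigma}^2 \bigr)^{1/2} + \sum_N \|\Phi_N\|_{C^\eta}$ satisfies \eqref{equ:tail}.
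\end{lemma}
\begin{proof}
 For the first sum use Minkowski's inequality, \eqref{equ:khinchin} and \eqref{equ:square_sum}. The unit-scale Bernstein inequality $\|\Phi_{k,i}\|_{L^q} \lesssim \|\Phi_{k,i}\|_{L^2}$ of \cite[Lemma 2.1]{LM} gives in the same way that $\|\Phi_N\|_{L^j(\Omega; L^q)} \lesssim \sqrt{j} N^{-\sigma} \|f\|_{\cH^s}$ for $j \geq q$. Since $\|\Phi_N\|_{C^\eta} \lesssim N^{\sigma - 4\eps} \|\Phi_N\|_{L^q}$, we may sum over $N$.
\end{proof}

\section{The constraint equations} \label{sec:constraints}

This section is deterministic. Let $(f_1, f_2)$ be any real TT pair, put $\Phi = (\nabla f_1, f_2)$, and let $(\bar g, K)$ be given by \eqref{equ:adm} with this pair in place of $f^\omega$. Set $\gamma = \bar g - \mathbf e$ and $U = (\nabla \gamma, K)$. The linear parts of the constraint equations are
\begin{equation*}
 \pa_i \pa_j \gamma_{ij} - \Delta \gamma_{ii} = -2 \Delta \phi, \qquad \pa_i K_{ij} - \pa_j K_{ii} = \Delta Y_j.
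\end{equation*}
After writing the remaining top order terms in divergence form, we see that \eqref{equ:constraints} reads
\begin{equation} \label{equ:elliptic}
 \Delta (\phi, Y) = \dv \bigl( \cA(\gamma) U \bigr) + \mathcal{Q}(\gamma)(U, U),
\end{equation}
where the matrix $\cA$ and the bilinear map $\mathcal Q$ are smooth near $\gamma = 0$, and $\cA(0) = 0$. Since $U - \Phi$ is a fixed linear function of $\nabla(\phi, Y)$, we obtain
\begin{equation} \label{equ:fixed_point}
 U = \Phi + \cR \bigl( \cA(\gamma) U \bigr) + \cS \bigl( \mathcal{Q}(\gamma)(U, U) \bigr), \qquad \gamma = \cI U.
\end{equation}
Here $\cI$ is $\Delta^{-1} \dv$ applied to the first component. The operators $\cR$, $\cS$, $\cI$ are real Fourier multipliers whose symbols are smooth away from the origin and homogeneous of degrees $0$, $-1$, $-1$. Conversely, let $U \in \cX$ be a small solution of \eqref{equ:fixed_point}. Then \eqref{equ:elliptic} defines $(\phi, Y) \in \dot H^1$ with gradient in $\cX$, we have $\cI U = f_1 + \phi \mathbf e$, and \eqref{equ:constraints} holds.

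The data \eqref{equ:wave_data} have the form $u[0] = (\gamma, \cG(\gamma) U)$ with a smooth matrix $\cG$, where $\gamma$ is extended by zero to a spacetime tensor. The principal part of the derivative of the map $\Phi \mapsto u[0]$ is
\begin{equation*}
 \cT_\Phi V = \bigl( \cI V', \cG(\gamma) V' \bigr), \qquad V' = (1 - \cR \cA(\gamma))^{-1} V.
\end{equation*}
This operator is bounded from $L^2$ to $\dot H^1 \times L^2$ when $\|\gamma\|_{L^\infty}$ is small.

\begin{lemma} \label{lem:constraints}
 If $\|\Phi\|_\cX \leq \delta$, then \eqref{equ:fixed_point} has a unique solution with $\|U\|_\cX \leq 2\delta$. It is a Lipschitz function of $\Phi$ in $\cX$, and
 \begin{equation} \label{equ:data_bounds}
  \|\pa u(0)\|_\cX \lesssim \|\Phi\|_\cX, \qquad \|\pa u(0)\|_{H^r} \lesssim \|\Phi\|_{H^r} \text{ for } r \in \{1, r_0\}.
 \end{equation}
 If $\tu[0]$ corresponds in the same way to $\tilde\Phi$, then
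 \begin{equation} \label{equ:data_difference}
  \|\pa(\tu - u)(0)\|_{H^{-2/3}} + \bigl\| (\tu - u)[0] - \cT_\Phi (\tilde\Phi - \Phi) \bigr\|_{\dot H^1 \times L^2} \lesssim \|\tilde\Phi - \Phi\|_{H^{-2/3}}.
 \end{equation}
\end{lemma}
\begin{proof}
 Treating low and high frequencies separately, we find that
 \begin{equation*}
  \cI: \cX \to W^{1,\infty}, \qquad \cR: \cX \to \cX, \qquad \cS: \cX \cap L^1 \to \cX, \qquad \cS: H^r \cap L^1 \to H^r
 \end{equation*}
 are bounded. Moreover, $W^{1,\infty} \cdot \cX \subset \cX$ and $\cX \cdot \cX \subset \cX \cap L^1$. Hence the nonlinear part of \eqref{equ:fixed_point} has Lipschitz constant $O(\delta)$ on the ball of radius $2\delta$ in $\cX$. By Moser's inequalities, its $H^r$ norm is $O(\delta \|U\|_{H^r})$ for $r \in \{1, r_0\}$. The contraction principle and the resulting $H^r$ bounds on the iterates give the assertions up to \eqref{equ:data_bounds}.

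 Let $U' = \tilde U - U$ and $\gamma' = \cI U'$. Writing $B$ for any function with $\|B\|_\cX \lesssim \delta$, we have
 \begin{equation} \label{equ:U_difference}
  U' - \cR (\cA(\gamma) U') = \tilde\Phi - \Phi + E, \qquad E = \cR(B \gamma') + \cS(B B \gamma') + \cS(B U').
 \end{equation}
 We claim that $\|E\|_{L^2} \lesssim \delta \|U'\|_{H^{-2/3}}$. By \eqref{equ:low_high}, $\|\gamma'\|_{L^2 + L^\infty} \lesssim \|U'\|_{H^{-2/3}}$. This bounds $B \gamma'$ in $L^2$ and $B B \gamma'$ in $L^1 \cap L^2$. For the last term we argue by duality. The adjoint $\cS^*$ maps $L^2$ to $H^1 + W^{1,\infty}$, and multiplication by $B$ maps this space to $H^{2/3}$ with norm $O(\delta)$, because $\eta, \sigma > \frac23$. This proves the claim.

 The operator $\cR \cA(\gamma)$ has norm $O(\delta)$ on $H^{-2/3}$ and on $L^2$. Thus \eqref{equ:U_difference} gives
 \begin{equation*}
  \|U'\|_{H^{-2/3}} + \bigl\| U' - (1 - \cR \cA(\gamma))^{-1} (\tilde\Phi - \Phi) \bigr\|_{L^2} \lesssim \|\tilde\Phi - \Phi\|_{H^{-2/3}}.
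 \end{equation*}
 Since $(\tu - u)[0] = (\gamma', \cG(\gamma) U' + B \gamma')$, we obtain \eqref{equ:data_difference}.
\end{proof}

Next we show that $\cT_\Phi$ maps a unit-scale piece to a plane wave with bounded amplitude.

\begin{lemma} \label{lem:plane_wave}
 Let $\|\Phi\|_\cX \leq \delta$ and $k \in \bZ^3 \setminus \{0\}$. Let $V \in L^2$ have Fourier support in $\{|\xi - k| \leq 2\}$. Then there are $\chi_0, \chi_1$ with $\|(\chi_0, \chi_1)\|_{H^1 \cap W^{1,\infty}} \lesssim \|V\|_{L^2}$ and
 \begin{equation*}
  \bigl\| \cT_\Phi V - e^{i k \cdot x} (|k|^{-1} \chi_0, \chi_1) \bigr\|_{\dot H^1 \times L^2} \lesssim |k|^{-1} \|V\|_{L^2}.
 \end{equation*}
\end{lemma}
\begin{proof}
 Let $\|V\|_{L^2} = 1$. We denote multipliers and their symbols by the same letter. By the unit-scale Bernstein inequality, $e^{-i k \cdot x} V$ is bounded in $H^1 \cap W^{1,\infty}$. Since $\gamma$ is Lipschitz, so is $\chi = (1 - \cR(k) \cA(\gamma))^{-1} e^{-i k \cdot x} V$. Every smooth symbol $\cR'$ that is homogeneous of degree zero obeys $|\cR'(k + \xi) - \cR'(k)| \lesssim |\xi|/|k|$, whence
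 \begin{equation*}
  \bigl\| (\cR' - \cR'(k)) (e^{i k \cdot x} b) \bigr\|_{L^2} \lesssim |k|^{-1} \|\nabla b\|_{L^2}.
 \end{equation*}
 With $\cR' = \cR$ and $b = \cA(\gamma) \chi$, this shows that $V' = e^{i k \cdot x} \chi + O_{L^2}(|k|^{-1})$. Applying it again with $\cR' = \nabla \cI$, we obtain the claim for $\chi_0 = |k| \cI(k) \chi$ and $\chi_1 = \cG(\gamma) \chi$.
\end{proof}

\section{Averaging effects on a rough background} \label{sec:averaging}

In the first two subsections, $N \geq 2$ and $u$ is an $N$-admissible solution. We write $G^{\alpha\beta} = G^{\alpha\beta}(u)$ and set
\begin{equation*}
 \Box = G^{\alpha\beta} \pa_\alpha \pa_\beta, \qquad \cL v = \Box v - 2 Q(u)(\pa u, \pa v), \qquad m(t) = 1 + \|\pa u(t)\|_{C^\eps}.
\end{equation*}
From admissibility, the embedding $H^{1 + \sigma} \subset C^\eps$ and \eqref{equ:reduced} we have
\begin{equation} \label{equ:m_bounds}
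 \|m\|_{L^2([0,1])} \lesssim 1, \qquad m(t) \lesssim N, \qquad \|\pa^2 u(t)\|_{L^2} \lesssim N^{1 - \sigma} + m(t).
\end{equation}
The following proposition takes the place of the unit-scale Bernstein inequality.

\begin{proposition} \label{prop:parametrix}
 Let $k \sim N$ and $\|(\chi_0, \chi_1)\|_{H^1 \cap W^{1,\infty}} \leq 1$. There is a function $F$ on $[0,1] \times \bR^3$ such that for all $t$,
 \begin{align}
  N \|F(t)\|_{L^2 \cap L^\infty} + \|\pa F(t)\|_{L^2 \cap L^\infty} &\lesssim 1, \label{equ:F_size} \\
  \|\cL F(t)\|_{L^2} &\lesssim m(t)^2 N^{-\sigma/2}, \label{equ:F_error} \\
  \bigl\| F[0] - e^{i k \cdot x} (|k|^{-1} \chi_0, \chi_1) \bigr\|_{\dot H^1 \times L^2} &\lesssim N^{-\sigma/2}. \label{equ:F_data}
 \end{align}
\end{proposition}

A rotation of $x$ preserves the form of \eqref{equ:reduced}, with uniform bounds on the coefficients. We may therefore assume that $k \cdot x = |k| x_1$. We write $x = (x_1, x')$ and $\nabla' = \nabla_{x'}$, and the indices $a, b$ range over $\{2, 3\}$.

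\subsection{The null foliation}

Let $\tau = \tau_\pm(u, \xi)$ be one of the two numbers for which the covector $(-\tau, \xi)$ is null for $G(u)$. It is smooth in $(u, \xi)$ for $\xi \neq 0$ and close to $\pm |\xi|$. For $c \in \bR$, the graph $\{x_1 = \psi(t, c, x')\}$ is a null hypersurface issuing from the plane $\{x_1 = c\}$ if
\begin{equation} \label{equ:eikonal}
 \pa_t \psi = \tau \bigl( u(t, \psi, x'), (1, -\nabla' \psi) \bigr), \qquad \psi(0, c, x') = c.
\end{equation}
From now on we regard $u$ and $\pa u$ as functions of $(t, c, x')$, and $\nabla'$ is taken at fixed $c$. Put
\begin{equation*}
 \zeta = \nabla' \psi, \qquad W = \nabla' \zeta, \qquad J = \pa_c \psi, \qquad n = (-\pa_t \psi, 1, -\zeta), \qquad \ell^\alpha = G^{\alpha\beta} n_\beta.
\end{equation*}
The derivatives at fixed $c$ are $\bpa_\mu = \pa_\mu - n_\mu \pa_1$. In particular $\bpa_1 = 0$ and $\bpa_\mu n_\nu = \bpa_\nu n_\mu$. Since $\ell^\alpha n_\alpha = 0$, the null generator is
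\begin{equation*}
 L = \ell^\alpha \pa_\alpha = \ell^\alpha \bpa_\alpha = \ell^0 X, \qquad X = \bpa_t + V \cdot \nabla', \qquad V^a = \ell^a/\ell^0 = \pa_{\xi_a} \tau.
\end{equation*}
The quantities $n$, $\ell$, $V$ are smooth functions of $(u, \zeta)$, and $|\ell^0| \sim 1$ for $|\zeta| \leq 1$. We write $\Lin(\cdots)$ and $\Quad(\cdots)$ for linear and quadratic forms in the listed arguments whose coefficients are smooth functions of $(u, \zeta)$.

Differentiating \eqref{equ:eikonal} in $x'$ and in $c$ gives
\begin{equation} \label{equ:transport}
 X \zeta = \Lin(\pa u), \qquad X \log J = \Lin(\pa u).
\end{equation}
Hence $X$ applied to a smooth function of $(u, \zeta)$ is $\Lin(\pa u)$, and $\bpa$ applied to it is $\Lin(\pa u, W)$. Let $\mathfrak h = G^{\mu\nu} \bpa_\mu n_\nu$. For any function $v$ we have
\begin{equation*}
 \bpa_\mu \bpa_\nu v = \pa_\mu \pa_\nu v - n_\mu \pa_\nu \pa_1 v - n_\nu \bpa_\mu \pa_1 v - (\bpa_\mu n_\nu) \pa_1 v,
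\end{equation*}
and therefore
\begin{equation} \label{equ:box}
 \Box v = G^{\mu\nu} \bpa_\mu \bpa_\nu v + (2L + \mathfrak h) \pa_1 v.
\end{equation}

We now derive the Raychaudhuri equation. Applying $G^{\mu\nu} \bpa_\mu \bpa_\nu$ to $G^{\alpha\beta} n_\alpha n_\beta = 0$ and using $\ell^\alpha \bpa_\mu \bpa_\nu n_\alpha = L \bpa_\mu n_\nu$, we find
\begin{equation*}
 2 L \mathfrak h + n_\alpha n_\beta G^{\mu\nu} \bpa_\mu \bpa_\nu G^{\alpha\beta} = \Quad(\pa u, W).
\end{equation*}
By \eqref{equ:reduced} we have $\Box G^{\alpha\beta} = \Quad(\pa u)$. So \eqref{equ:box} shows that the second term equals $-2 L (n_\alpha n_\beta \pa_1 G^{\alpha\beta}) + \Quad(\pa u, W)$. Thus $z = \mathfrak h - n_\alpha n_\beta \pa_1 G^{\alpha\beta}$ satisfies
\begin{equation} \label{equ:raychaudhuri}
 X z = \Quad(\pa u, W),
\end{equation}
an equation without second derivatives of $u$. Finally, let $\vartheta^a = dx^a - V^a dt$, so that $\bpa_\mu = (dt)_\mu X + \vartheta^a_\mu \bpa_a$. By \eqref{equ:transport} and symmetry, $\bpa_\mu n_\nu = -\vartheta^a_\mu \vartheta^b_\nu W_{ab} + \Lin(\pa u)$. Consequently
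\begin{equation} \label{equ:trace}
 A^{ab} W_{ab} = -z + \Lin(\pa u), \qquad A^{ab} = G^{\mu\nu} \vartheta^a_\mu \vartheta^b_\nu.
\end{equation}
The matrix $A$ is a smooth function of $(u, \zeta)$ and equals the identity at $(0,0)$.

For $y = (y_1, y')$ let $|y|_* = |y_1|^{1/2} + |y'|$ and $D_y v(c, x') = v(c + y_1, x' + y') - v(c, x')$.

\begin{lemma} \label{lem:foliation}
 The solution of \eqref{equ:eikonal} exists for $0 \leq t \leq 1$ and satisfies $|\zeta| + |J - 1| \lesssim \delta$. In particular, $(c, x') \mapsto (\psi, x')$ is uniformly bi-Lipschitz on $\bR^3$. At each time, and for $|y|_* \leq 1$,
 \begin{equation} \label{equ:foliation}
  \|W\|_{L^2 \cap L^\infty} \lesssim m, \qquad \|D_y (u, \zeta)\|_{L^\infty} \lesssim m |y|_*, \qquad \|D_y (u, \zeta, \pa u, W)\|_{L^2} \lesssim m |y|_*^\sigma.
 \end{equation}
\end{lemma}
\begin{proof}
 {\bf Step 1: H\"older estimates.} The function $u$ has many bounded derivatives. By the method of characteristics, \eqref{equ:eikonal} has a classical solution for as long as $\zeta$ and $W$ remain bounded. Let $\rho(t) = \|\pa u(t)\|_{C^\eps}$. We fix $c$, take H\"older norms in $x'$, and work on an interval where $|\zeta| \leq 1$ and $\int \|W\|_{C^\eps}^2 \, dt \leq \delta$. Then the restrictions of $u$ and $\pa u$ to the hypersurface have $C^\eps$ norms $O(\delta)$ and $O(\rho)$. Moreover $\nabla' V$ is bounded in $L^1_t L^\infty$, so the flow of $X$ is uniformly bi-Lipschitz. Initially $\zeta = W = 0$ and $z = \Lin(\pa u)$. Integrating \eqref{equ:transport} and \eqref{equ:raychaudhuri} along the flow, we obtain
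 \begin{equation*}
  \|\zeta\|_{C^\eps} + \|\log J\|_{L^\infty} + \|z\|_{C^\eps} \lesssim \delta.
 \end{equation*}
 Schauder's estimate for the Laplacian in $x'$ and \eqref{equ:trace} give
 \begin{equation*}
  \|W\|_{C^\eps} \lesssim \|\tr W\|_{C^\eps} + \|\zeta\|_{L^\infty} \lesssim \delta + \rho + \delta \|W\|_{C^\eps}.
 \end{equation*}
 Hence $\|W\|_{C^\eps} \lesssim \delta + \rho$ and $\int \|W\|_{C^\eps}^2 \, dt \lesssim \delta^2$. Both assumptions are improved, and these bounds hold on $[0,1]$.

 \medskip
 \noindent {\bf Step 2: Sobolev estimates.} Let $\cY = L^2_c H^\sigma_{x'}$, with norm $\|v\|_{L^2} + [v]$, where
 \begin{equation*}
  [v]^2 = \int_{|y'| \leq 1} \|D_{(0,y')} v\|_{L^2}^2 \, |y'|^{-2 - 2\sigma} \, dy'.
 \end{equation*}
 The norms below are finite, as one sees by differentiating \eqref{equ:transport} and using $\pa u \in C_t H^{r_0}$. Since $0 < \sigma < 1$, bi-Lipschitz maps act boundedly on $H^\sigma$. Thus $[u] + \|\pa u\|_\cY \lesssim 1$, and the flow of $X$ acts boundedly on $\cY$. From $\|v_1 v_2\|_\cY \lesssim \|v_1\|_{L^\infty} \|v_2\|_\cY + [v_1] \|v_2\|_{L^\infty}$ we get $\|\Lin(\pa u)\|_\cY \lesssim m (1 + \|\zeta\|_\cY)$. By \eqref{equ:transport} and Gronwall's inequality,
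 \begin{equation*}
  \|\zeta\|_\cY + \|J - 1\|_\cY \lesssim 1.
 \end{equation*}
 By Plancherel's theorem and \eqref{equ:trace}, $\|W\|_\cY \lesssim \|\tr W\|_\cY \lesssim \|z\|_\cY + m + \delta \|W\|_\cY$. Also $\|\Quad(\pa u, W)\|_\cY \lesssim m \|W\|_\cY + m^2$. So \eqref{equ:raychaudhuri} and Gronwall's inequality yield $\|z\|_\cY \lesssim 1$ and $\|W\|_\cY \lesssim m$.

 \medskip
 \noindent {\bf Step 3: Differences.} The bounds on $D_y u$ and $D_y \pa u$ hold because the change of variables is bi-Lipschitz. The bounds on $D_y \zeta$ and $D_y W$ for $y_1 = 0$ follow from Steps 1 and 2. It remains to consider $y = (y_1, 0)$. The function
 \begin{equation*}
  v = D_y \psi - y_1 = \int_0^{y_1} (J - 1)(c + c', x') \, dc'
 \end{equation*}
 satisfies $\|v\|_{L^\infty \cap \cY} \lesssim |y_1|$ and $\|\nabla'^2 v\|_{L^\infty \cap \cY} \lesssim m$. Interpolation gives $\|D_y \zeta\|_{L^\infty} = \|\nabla' v\|_{L^\infty} \lesssim (m |y_1|)^{1/2}$. Splitting the frequency in $x'$ at $R = |y_1|^{-1/2}$, we find
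 \begin{equation*}
  \|\nabla' v\|_{L^2} + \|\nabla'^2 v\|_{L^2} \lesssim R^{2 - \sigma} |y_1| + R^{-\sigma} m \lesssim m |y_1|^{\sigma/2}. \qedhere
 \end{equation*}
\end{proof}

\subsection{Proof of Proposition \ref{prop:parametrix}}

Write $\cL = \Box + b^\mu \pa_\mu$ with matrices $b^\mu = \Lin(\pa u)$. Since $\pa_1 = J^{-1} \pa_c$, we infer from \eqref{equ:box} that
\begin{equation} \label{equ:L_foliation}
 \cL v = G^{\mu\nu} \bpa_\mu \bpa_\nu v + b^\mu \bpa_\mu v + 2 \ell^0 J^{-1} (X + \beta) \pa_c v,
\end{equation}
where $\beta = (\mathfrak h + b^\mu n_\mu)/(2\ell^0) - X \log J = \Lin(\pa u, W)$. Only the derivative of $J$ along $X$ occurs here.

\medskip
\noindent {\bf Step 1: The amplitude.} Let $M = N^{1/2}$. Let $\tilde V$ and $\tilde\beta$ be the mollifications of $V$ and $\beta$ at scale $M^{-2}$ in $c$ and $M^{-1}$ in $x'$. For a multi-index $I = (i_1, i')$ put $\nabla_*^I = \pa_c^{i_1} \nabla'^{i'}$ and $\langle I \rangle = 2 i_1 + |i'|$. By \eqref{equ:foliation} we have $\|D_y V\|_{L^\infty} \lesssim m |y|_*$, $\|D_y \beta\|_{L^2} \lesssim m^2 |y|_*^\sigma$ and $\|\beta\|_{L^\infty} \lesssim m$. Hence, for $I \neq 0$,
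\begin{equation} \label{equ:mollified}
 \begin{gathered}
  \|V - \tilde V\|_{L^\infty} \lesssim m M^{-1}, \qquad \|\beta - \tilde\beta\|_{L^2} \lesssim m^2 M^{-\sigma}, \\
  \|\nabla_*^I \tilde V\|_{L^\infty} \lesssim m M^{\langle I \rangle - 1}, \quad \|\nabla_*^I \tilde\beta\|_{L^\infty} \lesssim m M^{\langle I \rangle}, \quad \|\nabla_*^I \tilde\beta\|_{L^2} \lesssim m^2 M^{\langle I \rangle - \sigma}.
 \end{gathered}
\end{equation}
Define $\chi_\pm$ by
\begin{equation} \label{equ:splitting}
 \chi_+ + \chi_- = \chi_0, \qquad \tau_+ \chi_+ + \tau_- \chi_- = i \chi_1,
\end{equation}
with $\tau_\pm$ evaluated at $(u(0,x), (1,0,0))$. These functions are bounded in $H^1 \cap W^{1,\infty}$ because $u(0)$ is Lipschitz. For each sign, let $a = a_\pm$ solve
\begin{equation*}
 (\tilde X + \tilde\beta) a = 0, \qquad \tilde X = \bpa_t + \tilde V \cdot \nabla',
\end{equation*}
where $a_\pm(0)$ is the isotropic mollification of $\chi_\pm$ at scale $M^{-1}$. Then $\|a_\pm(0) - \chi_\pm\|_{L^2} \lesssim M^{-1}$ and $\|\nabla^j a(0)\|_{L^2 \cap L^\infty} \lesssim M^{j-1}$ for $j \geq 1$. We claim that, for $1 \leq \langle I \rangle \leq 3$,
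\begin{equation} \label{equ:amplitude}
 \|a\|_{L^2 \cap L^\infty} \lesssim 1, \qquad \|\nabla_*^I a\|_{L^\infty} \lesssim M^{\langle I \rangle}, \qquad \|\nabla_*^I a\|_{L^2} + m^{-2} \|\tilde X \nabla_*^I a\|_{L^2} \lesssim M^{\langle I \rangle - \sigma}.
\end{equation}
The first bound holds because $\nabla' \tilde V$ and $\tilde\beta$ are bounded in $L^1_t L^\infty$. Next, $(\tilde X + \tilde\beta) \nabla_*^I a$ is a linear combination of the terms
\begin{equation*}
 \nabla_*^{I'} \tilde V \cdot \nabla' \nabla_*^{I - I'} a, \qquad (\nabla_*^{I'} \tilde\beta) \nabla_*^{I - I'} a, \qquad 0 \neq I' \leq I.
\end{equation*}
The derivatives falling on $a$ have weight at most $\langle I \rangle$. We place the coefficients in $L^\infty$, except that in the $L^2$ estimate of $(\nabla_*^I \tilde\beta) a$ we place $a$ in $L^\infty$. Then \eqref{equ:amplitude} follows from \eqref{equ:mollified} and Gronwall's inequality, by induction on $\langle I \rangle$.

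We also need time derivatives. From $\bpa_t = \tilde X - \tilde V \cdot \nabla'$ and \eqref{equ:amplitude},
\begin{equation*}
 \|\bpa_t a\|_{L^\infty} \lesssim M + m, \qquad \|\bpa_t a\|_{L^2} \lesssim M^{1 - \sigma} + m, \qquad \|\bpa_t \nabla' a\|_{L^2} \lesssim m^2 M^{2 - \sigma}.
\end{equation*}
Since $\bpa_t W = \nabla' \bpa_t \zeta$, we may write
\begin{equation*}
 \bpa_t \beta = \Lin(\pa^2 u) + \nabla' \cdot \Lin(\pa u, W) + \Quad(\pa u, W).
\end{equation*}
By \eqref{equ:m_bounds}, this gives $\|\bpa_t \tilde\beta\|_{L^2} \lesssim M^{2 - 2\sigma} + m M + m^2 \lesssim m^2 M^{2 - \sigma}$. Also $\|\bpa_t \tilde V\|_{L^\infty} \lesssim m$. Differentiating $\bpa_t a = -\tilde V \cdot \nabla' a - \tilde\beta a$ in time, we conclude that
\begin{equation} \label{equ:tangential}
 \|\bpa^2 a\|_{L^2} + m \|\bpa a\|_{L^2} \lesssim m^2 M^{2 - \sigma}.
\end{equation}

\medskip
\noindent {\bf Step 2: The approximate solution.} Set $F = F_+ + F_-$, where $F_\pm = |k|^{-1} e^{i |k| c} a_\pm$ in the coordinates of the respective foliation. The bound \eqref{equ:F_size} follows from Step 1, because $\pa_\mu = \bpa_\mu + n_\mu J^{-1} \pa_c$ and $m \lesssim N$. By \eqref{equ:L_foliation},
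\begin{equation*}
 |k| e^{-i |k| c} \cL F_\pm = G^{\mu\nu} \bpa_\mu \bpa_\nu a + b^\mu \bpa_\mu a + 2 \ell^0 J^{-1} \bigl( i |k| (X + \beta) a + (X + \beta) \pa_c a \bigr).
\end{equation*}
The first two terms are controlled by \eqref{equ:tangential}. For the other two, \eqref{equ:mollified} and \eqref{equ:amplitude} give
\begin{align*}
 \|(X + \beta) a\|_{L^2} &= \|(V - \tilde V) \cdot \nabla' a + (\beta - \tilde\beta) a\|_{L^2} \lesssim m^2 M^{-\sigma}, \\
 \|(X + \beta) \pa_c a\|_{L^2} &= \|(V - \tilde V) \cdot \nabla' \pa_c a + \tilde X \pa_c a + \beta \pa_c a\|_{L^2} \lesssim m^2 M^{2 - \sigma}.
\end{align*}
Since $|k|$ is comparable to $M^2$, this proves \eqref{equ:F_error}. At $t = 0$ we have $c = x_1$, $n = (-\tau_\pm, 1, 0, 0)$ and $\|\pa a_\pm(0)\|_{L^2} \lesssim 1$. Hence $\pa_\mu F_\pm(0) = i n_\mu e^{i k \cdot x} \chi_\pm + O_{L^2}(M^{-1})$, and \eqref{equ:F_data} follows from \eqref{equ:splitting}. \qed

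\subsection{Averaging effects}

Whenever $\|\Phi_{\leq N}\|_\cX \leq \delta$, let $u_N$ be the maximal classical solution of \eqref{equ:reduced} whose data are obtained from $\Phi_{\leq N}$ by Lemma \ref{lem:constraints}. Let $N \geq 2$, and consider the event on which $u_{N/2}$ is defined and $N$-admissible. On this event we form $\cL$ with $u = u_{N/2}$ and put $\cT = \cT_{\Phi_{\leq N/2}}$. For $k \sim N$, Lemma \ref{lem:plane_wave} and Proposition \ref{prop:parametrix} provide functions $F_{k,i}$ that satisfy \eqref{equ:F_size} and \eqref{equ:F_error} with an additional factor $\|\Phi_{k,i}\|_{L^2}$ on the right, as well as
\begin{equation*}
 \|F_{k,i}[0] - \cT \Phi_{k,i}\|_{\dot H^1 \times L^2} \lesssim N^{-\sigma/2} \|\Phi_{k,i}\|_{L^2}.
\end{equation*}
Define $F_N = \re \sum_{k \sim N, \, i} h_{k,i} F_{k,i}$ and
\begin{equation} \label{equ:Theta}
 \begin{split}
  \Theta_N &= N^{1 + \sigma} \|F_N\|_{L^q_t (L^2 \cap L^q)} + N^\sigma \|\pa F_N\|_{L^q_t (L^2 \cap L^q)} \\
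  &\quad + N^{\frac32 \sigma} \bigl( \|\cL F_N\|_{L^1_t L^2_x} + \|F_N[0] - \cT \Phi_N\|_{\dot H^1 \times L^2} \bigr).
 \end{split}
\end{equation}
Outside this event we set $\Theta_N = 0$.

\begin{lemma} \label{lem:averaging}
 The random variables $\Theta_N$ satisfy \eqref{equ:tail}, uniformly in $N$.
\end{lemma}
\begin{proof}
 The event above, the operators $\cL$ and $\cT$, and the explicitly constructed functions $F_{k,i}$ are Borel functions of the finitely many variables $h_{k',i'}$ with $|k'| \leq \frac{N}{2}$. We condition on these variables. The $h_{k,i}$ with $k \sim N$ are independent of them, so \eqref{equ:khinchin} applies. For $j \geq q$, Minkowski's inequality and \eqref{equ:square_sum} give the conditional bounds
 \begin{align*}
  \|\pa F_N\|_{L^j_\omega L^q_t (L^2 \cap L^q)} &\lesssim \sqrt{j} \Bigl( \sum_{k \sim N, \, i} \|\pa F_{k,i}\|_{L^\infty_t (L^2 \cap L^\infty)}^2 \Bigr)^{1/2} \lesssim \sqrt{j} N^{-\sigma} \|f\|_{\cH^s}, \\
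  \|\cL F_N\|_{L^j_\omega L^1_t L^2_x} &\lesssim \sqrt{j} \int_0^1 \Bigl( \sum_{k \sim N, \, i} \|\cL F_{k,i}(t)\|_{L^2}^2 \Bigr)^{1/2} dt \lesssim \sqrt{j} N^{-\frac32 \sigma} \|f\|_{\cH^s}.
 \end{align*}
 In the second line we used that $m$ does not depend on $k$. The other two terms in \eqref{equ:Theta} are estimated like the first line. The constants are deterministic, so $\|\Theta_N\|_{L^j(\Omega)} \lesssim \sqrt{j} \|f\|_{\cH^s}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:main}

Define
\begin{equation*}
 \Omega_f = \bigl\{ \omega \in \Omega : \Theta_N \leq \delta^2 N^\eps \text{ for all dyadic } N \geq 1 \bigr\}.
\end{equation*}
If $\|f\|_{\cH^s} \leq 1$, then \eqref{equ:probability} follows by summing the bounds of Lemmas \ref{lem:random_data} and \ref{lem:averaging}. Otherwise it holds trivially after enlarging $C$. For the rest of this section, let $\omega \in \Omega_f$. Then $\|\Phi_{\leq N}\|_\cX \lesssim \delta^2$, so $u_N$ is defined for every $N$. By \eqref{equ:data_bounds}, \eqref{equ:energy} and interpolation,
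\begin{equation} \label{equ:uN_bounds}
 \|\pa u_N(0)\|_\cX \lesssim \delta^2, \qquad \|\pa u_N\|_{L^\infty_t H^r} \lesssim \delta^2 N^{r - \sigma} \text{ for } \sigma \leq r \leq r_0,
\end{equation}
on every interval $[0,T] \subset [0,1]$ on which $\|\pa u_N\|_{L^2_t \cZ} \leq \delta$. We deduce the theorem from the next proposition, in which $u_{1/2} = 0$.

\begin{proposition} \label{prop:main}
 For every dyadic $N \geq 1$, the solution $u_N$ exists on $[0,1]$ and satisfies
 \begin{equation} \label{equ:increment}
  \|\pa (u_N - u_{N/2})\|_{L^2_t \cZ} \lesssim \delta^2 N^{-\eps}.
 \end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Since $\Theta_1 \leq \delta^2$, the sequence $\Phi_{\leq N}$ converges in $\cX$ to $(\nabla f_1^\omega, f_2^\omega)$. Lemma \ref{lem:constraints} gives (i) and shows that $u_N[0]$ converges to the data \eqref{equ:wave_data}. Let $w_N = u_N - u_{N/2}$ and
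 \begin{equation*}
  c_N = \sum_{N' \leq N} (N'/N)^{1 - \sigma} \|\Phi_{N'}\|_{H^\sigma},
 \end{equation*}
 which is a square summable sequence. By Proposition \ref{prop:main} and \eqref{equ:uN_bounds}, all the $u_N$ are small. Lemma \ref{lem:difference} and \eqref{equ:data_difference} give $\|\pa w_N\|_{L^\infty_t H^{-2/3}} \lesssim N^{-\frac23 - \sigma} c_N$, while \eqref{equ:energy} and \eqref{equ:data_bounds} give $\|\pa w_N\|_{L^\infty_t H^1} \lesssim N^{1 - \sigma} c_N$. Therefore
 \begin{equation*}
  \|\Pi_\lambda \pa w_N\|_{L^\infty_t H^\sigma} \lesssim \min \bigl( (\lambda/N)^{\sigma + \frac23}, (N/\lambda)^{1 - \sigma} \bigr) c_N.
 \end{equation*}
 By Schur's test, $\pa u_N$ converges in $C([0,1]; H^\sigma)$. By \eqref{equ:increment}, it converges in $L^2_t \cZ$. In particular, $u_N$ converges uniformly to a small solution $u$ of \eqref{equ:reduced}, and the Christoffel symbols of $\mathbf m + u_N$ converge in $C_t L^2_x$. By Proposition \ref{prop:classical}, these metrics are vacuum and satisfy the wave coordinate condition. Since the Ricci tensor has the form $\pa \Gamma + \Gamma \Gamma$, both properties pass to $g = \mathbf m + u$. This proves (ii) and (iii).

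 Finally, let $\tu$ be another solution as in Remark \ref{rem:uniqueness}, and suppose that it agrees with $u$ up to a time $t_0 < 1$. Since $\|\pa u(t_0)\|_{H^\sigma} \lesssim \delta^2$, both solutions are small on a short interval starting at $t_0$. They agree there by Lemma \ref{lem:difference}, and hence they agree on $[0,1]$.
\end{proof}

Proposition \ref{prop:main} rests on the following a priori estimate, which we prove at the end of the section. This is where the averaging effects enter.

\begin{lemma} \label{lem:step}
 Let $N \geq 2$ and $0 < T \leq 1$. Suppose that $u_{N/2}$ exists on $[0,1]$, that $u_N$ exists on $[0,T]$, and that $\pa u_{N/2}$ and $\pa u_N$ have $L^2_t \cZ$ norms at most $\frac{\delta}{2}$ on these intervals. Then \eqref{equ:increment} holds on $[0,T]$, with a constant independent of $T$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:main}]
 For $N = 1$ the claim follows from \eqref{equ:uN_bounds}, the embedding $H^2 \subset \cZ$ and a continuity argument. Suppose that it holds up to $N/2$. As long as $\|\pa u_N\|_{L^2([0,T]; \cZ)} \leq \frac{\delta}{2}$, Lemma \ref{lem:step} gives
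 \begin{equation*}
  \|\pa u_N\|_{L^2([0,T]; \cZ)} \leq C \delta^2 \sum_{N' \leq N} (N')^{-\eps} \leq \tfrac{\delta}{4}.
 \end{equation*}
 By continuity in $T$ and Proposition \ref{prop:classical}, we can take $T = 1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
 Let $u = u_{N/2}$ and $\tu = u_N$. By \eqref{equ:uN_bounds}, both solutions are small and $u$ is $N$-admissible. So $F = F_N$ is defined, and the right-hand side of \eqref{equ:Theta} is at most $\delta^2 N^\eps$. On $[0,T]$ we write
 \begin{equation*}
  w = \tu - u = F + v, \qquad \rho(t) = \|\pa u(t)\|_\cZ + \|\pa \tu(t)\|_\cZ.
 \end{equation*}
 Lemma \ref{lem:difference}, \eqref{equ:data_difference} and \eqref{equ:low_high} give
 \begin{equation} \label{equ:weak}
  \|\Pi_1 w\|_{L^\infty_{t,x}} + \|\Pi_{>1} w\|_{L^\infty_t L^2_x} + \|\Pi_{>1} v\|_{L^2_t L^2_x} \lesssim \delta^2 N^{-\frac23 - \sigma}.
 \end{equation}
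 Let $\Lambda$ be comparable to $N^{1 + \eps}$. By \eqref{equ:uN_bounds} with $r = r_0$,
 \begin{equation} \label{equ:very_high}
  \|\Pi_{> \Lambda} \pa u\|_{L^\infty_t H^3} + \|\Pi_{> \Lambda} \pa \tu\|_{L^\infty_t H^3} \lesssim \delta^2 N^{-2}.
 \end{equation}
 We claim that
 \begin{equation} \label{equ:remainder}
  \|v\|_{S^1} \lesssim \mathcal{E}, \qquad \mathcal{E} := \delta^2 N^{-\frac32 \sigma + \eps}.
 \end{equation}
 The left-hand side is finite by \eqref{equ:F_size}, and $\|\pa v(0)\|_{L^2} \lesssim \mathcal E$ by \eqref{equ:data_difference} and \eqref{equ:Theta}. Subtracting the equations for $\tu$ and $u$ gives
 \begin{equation*}
  \cL w = Q(u)(\pa w, \pa w) + (Q(\tu) - Q(u))(\pa \tu, \pa \tu) - (G^{\alpha\beta}(\tu) - G^{\alpha\beta}(u)) \pa_\alpha \pa_\beta \tu.
 \end{equation*}
 We use that $G^{00}$ is constant, that $|\cP v - \cL v| \lesssim \rho |\pa v|$, and that $|\pa w|^2 \leq 2 |\pa w| |\pa v| + |\pa F|^2$. This yields
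 \begin{align*}
  |\cP v| &\lesssim \bigl( |\cL F| + \rho |\pa v| \bigr) + |\pa F|^2 + |w| |\pa \tu|^2 + \bigl( |\Pi_1 w| + |\Pi_{>1} F| \bigr) |\nabla \pa \tu| + |\Pi_{>1} v| |\nabla \pa \tu| \\
  &= I + II + III + IV + V.
 \end{align*}
 We bound each term in $L^1_t L^2_x$. Note that $\frac13 - 2\sigma + 6\eps \leq -\frac32 \sigma$ by \eqref{equ:eps}.

 \medskip
 \noindent {\bf Term I:} This is $O(\mathcal E + \delta \|v\|_{S^1})$.

 \medskip
 \noindent {\bf Term II:} We have $\|\pa F\|_{L^2_t L^4_x}^2 \lesssim \delta^4 N^{-2\sigma + 2\eps} \lesssim \mathcal E$.

 \medskip
 \noindent {\bf Term III:} Since $|\pa \tu|^2$ is bounded in $L^1_t (L^2 \cap L^\infty)$, this is $O(\mathcal E)$ by \eqref{equ:weak}.

 \medskip
 \noindent {\bf Term IV:} By H\"older's inequality, Sobolev embedding and \eqref{equ:uN_bounds}, this is at most a constant times
 \begin{equation*}
  \|\Pi_1 w\|_{L^\infty_{t,x}} \|\pa \tu\|_{L^\infty_t H^1} + \|F\|_{L^q_{t,x}} \|\pa \tu\|_{L^\infty_t H^{1 + \eps}} \lesssim \delta^2 \bigl( N^{\frac13 - 2\sigma} + N^{-2\sigma + 2\eps} \bigr) \lesssim \mathcal E.
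 \end{equation*}

 \noindent {\bf Term V:} Let $v^h = \Pi_{>1} v$. The frequencies of $\pa \tu$ above $\Lambda$ contribute $O(\mathcal E)$ by \eqref{equ:weak} and \eqref{equ:very_high}. For $\lambda \leq \Lambda$ we split $v^h$ at frequency $\lambda$. For the high part we use the $C^\eps$ norm of $\pa \tu$, and for the low part its norm in $C^\eta + H^{\kappa + \eps}$. This gives
 \begin{equation*}
  \|v^h \nabla \Pi_\lambda \pa \tu\|_{L^2} \lesssim \rho \bigl( \lambda^{-\eps} \|\nabla v\|_{L^2} + \lambda^{1 - \eta} \|v^h\|_{L^2} + \lambda^{1 - \kappa - \eps} \|\Pi_{\leq \lambda} v^h\|_{L^\infty} \bigr).
 \end{equation*}
 Since $\kappa > 1$, we have $\|\Pi_{\leq \lambda} v^h\|_{L^p_t L^\infty_x} \lesssim \lambda^{\kappa - 1} \|v\|_{S^1}$. We integrate in time, sum over $\lambda \leq \Lambda$ and use \eqref{equ:weak} together with $\Lambda^{1 - \eta} \lesssim N^{1 - \sigma + 6\eps}$. The resulting bound is
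 \begin{equation*}
  \delta \|v\|_{S^1} + \delta^2 N^{\frac13 - 2\sigma + 6\eps} \lesssim \delta \|v\|_{S^1} + \mathcal E.
 \end{equation*}

 \medskip
 By \eqref{equ:S1} we obtain $\|v\|_{S^1} \lesssim \mathcal E + \delta \|v\|_{S^1}$, which proves \eqref{equ:remainder}. To conclude, write
 \begin{equation*}
  \pa w = \Pi_{> \Lambda} \pa w + \Pi_{\leq \Lambda} \pa F + \Pi_{\leq \Lambda} \pa v.
 \end{equation*}
 The first term is controlled by \eqref{equ:very_high}. For the other two, Bernstein's inequality, \eqref{equ:remainder} and \eqref{equ:eps} give
 \begin{align*}
  \|\Pi_{\leq \Lambda} \pa F\|_{L^2_t C^\eta} &\lesssim \Lambda^{\sigma - 4\eps} \|\pa F\|_{L^q_{t,x}} \lesssim \delta^2 N^{-\eps}, \\
  \|\Pi_{\leq \Lambda} \pa v\|_{L^2_t (C^\eps \cap H^{\kappa + \eps})} &\lesssim \Lambda^{\kappa + \eps} \|v\|_{S^1} \lesssim \delta^2 N^{\frac76 + 5\eps - \frac32 \sigma} \lesssim \delta^2 N^{-\eps}. \qedhere
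 \end{align*}
\end{proof}

\section{Proof of Theorem \ref{thm:curvature}} \label{sec:curvature}

\begin{proof}[Proof of Theorem \ref{thm:curvature}]
 Let $\omega \in \Omega_f$ and $\gamma = \bar g - \mathbf e = f_1^\omega + \phi \mathbf e$. The Ricci tensor has the form
 \begin{equation*}
  \Ric(\bar g) = \Ric_0 + \dv \bigl( \cA'(\gamma) \nabla \gamma \bigr) + \mathcal{Q}'(\gamma)(\nabla \gamma, \nabla \gamma), \qquad \cA'(0) = 0,
 \end{equation*}
 where the last term lies in $L^2$. Since $f_1^\omega$ is TT, the linear part is $\Ric_0 = -\frac12 (\Delta \gamma + \nabla^2 \phi)$, and its Euclidean trace is $-2 \Delta \phi$. So $\nabla \gamma$ is obtained from $\Ric_0$ by a Fourier multiplier of degree $-1$. Suppose that $\Ric(\bar g) \in L^2$, and let $D_y$ now denote differences in $x$. Since $\|\gamma\|_{W^{1,\infty}} \lesssim \delta$, we obtain
 \begin{equation*}
  \|D_y \nabla \gamma\|_{L^2} \lesssim |y| \bigl( 1 + \|\Ric(\bar g)\|_{L^2} \bigr) + \delta \|D_y \nabla \gamma\|_{L^2}.
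 \end{equation*}
 Hence $\nabla \gamma \in H^1$, and the trace-free part $f_1^\omega$ of $\gamma$ belongs to $H^2$.

 Suppose next that $\bar\nabla K \in L^2$. The Christoffel symbols of $\bar g$ are bounded, so $K \in H^1$. The tensor $f_2^\omega$ is the orthogonal projection of $K$ onto the TT tensors, and this projection is a bounded Fourier multiplier. Thus $f_2^\omega \in H^1$.

 It remains to see that the randomization does not regularize. If the Gaussian series $f_i^\omega$ belongs to $H^r$ with positive probability, then $\mathbb{E} \|f_i^\omega\|_{H^r}^2 < \infty$ by the zero-one law and Fernique's theorem. For $|k| > 2$, the tensor $P_k f_i$ and its complex conjugate have disjoint Fourier supports. Therefore
 \begin{equation*}
  \mathbb{E} \|f_i^\omega\|_{H^r}^2 = \sum_k \|\re P_k f_i\|_{H^r}^2 \geq \frac12 \sum_{|k| > 2} \|P_k f_i\|_{H^r}^2,
 \end{equation*}
 and so $f_i \in H^r$. Taking $(i, r) = (1, 2)$ and $(i, r) = (2, 1)$ proves the theorem.
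\end{proof}

\end{document}
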